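\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem{proc}{Procedure}
\newtheorem{assumption}{Condition}
\newcommand{\qed}{\hfill$\Box$}
\newcommand{\wFDR}{\mathrm{wFDR}}
\newcommand{\ETP}{\mathrm{ETP}}
\newcommand{\Hn}{\mathcal H_0}
\newcommand{\Pb}{\bar\Phi}
\numberwithin{equation}{section}

\begin{document}

\title{Exact and Uniformly Most Powerful Control of the\\ Weighted False Discovery Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For independent $p$-values, the false discovery rate (FDR) of the Benjamini--Hochberg procedure is exactly $\pi_0\alpha$, where $\pi_0$ is the proportion of true nulls. We prove a converse. Call a procedure monotone if a rejected hypothesis stays rejected when its own $p$-value is lowered. Every monotone procedure whose FDR never exceeds $\pi_0\alpha$ rejects a subset of what the Benjamini--Hochberg procedure rejects. This holds for any number of tests, and with arbitrary decision and procedural weights. It follows from a comparison principle that also applies to correlated tests. For normal statistics with any known nonsingular covariance, and for $t$-tests in the normal linear model, we show that there is one and only one monotone procedure with FDR equal to $\pi_0\alpha$ at all parameter values. It is deterministic, and it contains every monotone procedure that meets the same bound conditionally. We also give a power guarantee under correlation, and an asymptotic limit for procedures that adapt to $\pi_0$.
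\end{abstract}

\section{Introduction}

Hypotheses in a large study often differ in importance, in plausibility and in the cost of a mistake. Benjamini and Hochberg (1997) expressed such differences through \emph{decision weights}, which enter the error rate and lead to the weighted false discovery rate (wFDR). \emph{Procedural weights} instead rescale the $p$-values (Genovese et al., 2006). With either kind, one would like to know which procedure makes the most discoveries for a given error guarantee.

Basu, Cai, Das and Sun (2018) took up this question in the framework of Sun and Cai (2007). They derived an oracle ranking and a data-driven rule that mimics it. Their analysis assumes independent statistics drawn from a mixture model, gives asymptotic guarantees for the data-driven rule, and replaces the wFDR by a ratio of expectations. The last step matters, because the optimal rule for the FDR itself can be quite different (Heller and Rosset, 2021; Nie and Wu, 2023).

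Two basic questions remain. First, is the procedure of Benjamini and Hochberg (1995; BH) optimal in any exact sense, against competitors of arbitrary form? Second, what should replace it when the tests are correlated, as they are in regression and in association studies? The second question has become more pressing. Dobriban (2026) showed that BH can exceed its level for correlated two-sided Gaussian tests, and Lei (2026) showed that the inflation factor is unbounded as $\alpha\to0$. Wei (2026) gave an upper bound of order $\alpha\log(1/\alpha)$.

We answer both questions within the class of monotone procedures. The wFDR is a sum of contributions from the true nulls. Conditioning each contribution on a sufficient statistic, as in Fithian and Lei (2022), gives a function that we call the \emph{budget} of the hypothesis. Our main theorem states that smaller budgets force a smaller rejection set. This is not obvious, since an extra rejection enlarges the denominator of the false discovery proportion and so lowers the contributions of all the other rejections. We show that this dilution can never pay for itself.

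There are three main consequences.
\begin{enumerate}
\item Under independence, weighted BH is the largest monotone procedure that satisfies its own error bound. It is therefore uniformly most powerful in that class, for all alternatives and all gains at once.
\item For correlated normal and $t$ statistics, there is a unique monotone procedure for which the identity $\mathrm{FDR}=\pi_0\alpha$ remains true. A signed version also controls directional errors.
\item Monotone procedures are parametrized by their budgets, and wFDR control is a set of linear constraints on the budgets. Procedural weights are precisely the constant budgets.
\end{enumerate}

Section 2 sets up the problem. Section 3 states the main results and compares them with earlier work. Section 4 studies power, Section 5 takes up practical matters, and Section 6 lists the limitations. The proofs are in Section 7.

\section{Problem Formulation}

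\subsection{Model and notation}

Data $X$ are used to test $H_1,\ldots,H_m$. The distribution $P$ of $X$ belongs to a model $\mathcal P$, and $\Hn=\Hn(P)$ is the set of true nulls. Every $P\in\mathcal P$ is absolutely continuous with respect to a reference distribution $P_0$, under which all the nulls hold. ``Almost surely'' (a.s.) refers to $P_0$, and hence holds under every $P$. We write $E_0$ for expectation under $P_0$, and $\Pb$ for the standard normal tail function.

\begin{assumption}\label{c1}
For each $i$ there are a statistic $S_i$, a $p$-value $p_i$ and a known kernel $K_i$ such that:
(i) $K_i(S_i,\cdot)$ is the conditional distribution of $X$ given $S_i$, under $P_0$ and whenever $H_i$ is true;
(ii) for every $s$, under $K_i(s,\cdot)$, we have $S_i=s$ and $p_i$ is uniform on $[0,1]$.
\end{assumption}

Fix $u\in(0,1]$, the largest $p$-value that may be rejected. The next condition says that all the tests measure evidence on a common scale.

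\begin{assumption}\label{c2}
There is a $P_0$-integrable statistic $\Psi$ such that, for each $i$,
\begin{equation}\label{pot}
\Psi=\varphi_i(S_i)+h_i(p_i)\quad\mbox{a.s.},
\end{equation}
where $h_i$ is integrable on $(0,1)$ and strictly decreasing on $(0,u]$.
\end{assumption}

\begin{example}[Independent tests]\label{e1}{\rm
The $p$-values are independent, the nulls are uniform, and the non-nulls have arbitrary densities. Take $S_i=(p_j)_{j\ne i}$, $u=1$ and $\Psi=-\sum_jp_j$.}
\end{example}

\begin{example}[Correlated $z$-tests]\label{e2}{\rm
Let $X\sim N(\mu,\Sigma)$, where $\Sigma$ is a known nonsingular correlation matrix, and let $H_i:\mu_i=0$. The statistic $S_i=X-\Sigma_{\cdot i}X_i$ is independent of $X_i$, and
\[
\Psi=X^\top\Sigma^{-1}X=S_i^\top\Sigma^{-1}S_i+X_i^2 .
\]
Both conditions hold, with $u=1$ for two-sided $p$-values and $u=1/2$ for one-sided ones.}
\end{example}

\begin{example}[Linear model]\label{e3}{\rm
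Let $X\sim N(Z\mu,\sigma^2I_n)$, where $Z$ has full column rank $m<n$ and $\sigma$ is unknown. Test $H_i:\mu_i=0$ with the usual statistic $t_i$ on $\nu=n-m$ degrees of freedom. Take $S_i=(Z_{-i}^\top X,|X|^2)$. Under $H_i$ and given $S_i$, the residual of $X$ on $Z_{-i}$ is uniform on a sphere. Its squared length $\mathrm{RSS}_{-i}$ is a function of $S_i$. With RSS the residual sum of squares of the full model,
\[
\Psi=-\log\mathrm{RSS}=-\log\mathrm{RSS}_{-i}+\log(1+t_i^2/\nu).
\]
Both conditions hold, with $u$ as in Example \ref{e2}.}
\end{example}

\subsection{Weighted error criterion, power function and budgets}

A procedure is a vector $\delta=\delta(X)\in\{0,1\}^m$ with rejection set $R=\{i:\delta_i=1\}$. Fix decision weights $a_i>0$ and gains $b_i\ge0$. Write $a(R)=\sum_{i\in R}a_i$ and $A=\sum_ia_i$. With $0/0=0$, set
\[
\wFDR=E\left\{\frac{a(R\cap\Hn)}{a(R)}\right\},\qquad \ETP=E\Big(\sum_{i\notin\Hn}b_i\delta_i\Big).
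\]
This is the wFDR of Benjamini and Hochberg (1997). It is the FDR when the $a_i$ are equal.

We call $\delta$ \emph{monotone} if there are measurable thresholds $\tau_i$, with values in $[0,u]$, such that
\[
\delta_i=I\{p_i\le\tau_i(S_i)\}\quad\mbox{a.s.}
\]
We then write $R_\tau$ for the rejection set. In Example \ref{e1} this asks only that a rejected hypothesis stay rejected when its own $p$-value is lowered. The threshold may depend on the other $p$-values in any way, and no symmetry or stepwise form is assumed. In Examples \ref{e2} and \ref{e3}, the $p$-value is lowered with $S_i$ held fixed.

The \emph{budget} of $H_i$ is
\[
c_i^\tau(s)=\int\frac{a_i\,I(i\in R_\tau)}{a(R_\tau)}\,dK_i(s,\cdot).
\]
By Condition \ref{c1},
\begin{equation}\label{dec}
\wFDR=\sum_{i\in\Hn}E\{c_i^\tau(S_i)\}\qquad\mbox{for every }P\in\mathcal P .
\end{equation}
We say that $\delta'$ \emph{contains} $\delta$ if $R\subseteq R'$ a.s. In that case $\delta'$ has at least the ETP of $\delta$, for every $P$ and all gains $b_i$.

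\section{Optimal Procedure for wFDR Control}

\subsection{Comparison principle and optimal procedure}

\begin{theorem}\label{t1}
Assume Conditions \ref{c1} and \ref{c2}. If two monotone procedures satisfy $c_i^\tau(S_i)\le c_i^{\tau'}(S_i)$ a.s.\ for every $i$, then $R_\tau\subseteq R_{\tau'}$ a.s. In particular, a monotone procedure is determined by its budgets.
\end{theorem}

Conversely, any budgets can be implemented. Let $\beta_i(s)\ge0$ be measurable target budgets. For thresholds $\tau$, define
\begin{equation}\label{B}
B_i(t;s,\tau)=\int\frac{a_i\,I(p_i\le t)}{a(R_\tau\cup\{i\})}\,dK_i(s,\cdot),\qquad
\Gamma_i(\tau)(s)=\max\{t\in[0,u]:B_i(t;s,\tau)\le\beta_i(s)\}.
\end{equation}
Thus $\Gamma$ resets each threshold to spend its budget, given the other decisions.

\begin{proc}\label{p1}
Start from $\tau^0\equiv u$ and set $\tau^{n+1}=\Gamma(\tau^n)$. Let $\tau^\beta=\lim_n\tau^n$. Reject $H_i$ if $p_i\le\tau_i^\beta(S_i)$.
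\end{proc}

\begin{theorem}\label{t2}
Under Condition \ref{c1} the limit $\tau^\beta$ exists, and the following hold.
\begin{itemize}
\item[{\rm(i).}] The budgets of Procedure \ref{p1} are at most $\beta_i(s)$. Equality holds wherever $\tau_i^\beta(s)<u$ or $\beta_i(s)\le ua_i/A$.
\item[{\rm(ii).}] Procedure \ref{p1} contains every monotone procedure whose budgets are a.s.\ at most $\beta$. If those budgets are at most $\beta$ everywhere, the containment holds everywhere.
\item[{\rm(iii).}] Suppose that Condition \ref{c2} also holds. Start the iteration from any thresholds whose budgets are at most $\beta$. Then every iterate has budgets at most $\beta$, and the iterates increase a.s.\ to $\tau^\beta$.
\end{itemize}
\end{theorem}

Together with (\ref{dec}), the two theorems describe all monotone procedures with $\wFDR\le\alpha$. They are exactly the versions of Procedure \ref{p1} with $\beta$ in the convex set
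\begin{equation}\label{feas}
\Big\{\beta:\ \sum_{i\in\Hn(P)}E_P\,\beta_i(S_i)\le\alpha\ \mbox{ for all }P\in\mathcal P\Big\}.
\end{equation}
Indeed, a monotone procedure coincides with Procedure \ref{p1} run with its own budgets.

\subsection{Independent tests}

Fix levels $\alpha_1,\ldots,\alpha_m\ge0$. The \emph{weighted BH procedure} rejects the largest set $R$ such that
\begin{equation}\label{sc}
p_i\le\alpha_i\,a(R)/a_i\qquad\mbox{for all }i\in R .
\end{equation}
The choice $\alpha_i=\alpha a_i/A$ gives the procedure of Benjamini and Hochberg (1997), and BH when the $a_i$ are equal. Other choices add procedural weights. The procedure is known to satisfy
\begin{equation}\label{add}
\wFDR\le\sum_{i\in\Hn}\alpha_i
\end{equation}
under independence and under positive regression dependence (Benjamini and Yekutieli, 2001; Blanchard and Roquain, 2008; Ramdas et al., 2019). For BH the right side is $\pi_0\alpha$.

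\begin{corollary}\label{cor1}
In Example \ref{e1}, the following hold for every $m$ and all weights.
\begin{itemize}
\item[{\rm(i).}] If $\delta$ and $\delta'$ are monotone and $\wFDR(\delta)\le\wFDR(\delta')$ for all $P\in\mathcal P$, then $\delta'$ contains $\delta$.
\item[{\rm(ii).}] Weighted BH contains every monotone procedure that satisfies (\ref{add}) for all $P\in\mathcal P$.
\item[{\rm(iii).}] If $\alpha_i\le a_i/A$ for all $i$, it is the only monotone procedure that satisfies (\ref{add}) with equality for all $P\in\mathcal P$.
\end{itemize}
\end{corollary}

By (i), a monotone procedure cannot gain any rejection without raising its wFDR under some distribution. By (ii), maximizing the ETP over all monotone procedures with a guarantee of the form (\ref{add}) reduces exactly to choosing $m$ numbers. The gains and the alternatives affect the optimal procedure only through these numbers.

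\begin{remark}{\rm
Neither restriction in (ii) can be dropped when $m\ge2$ and $0<\alpha<1$. The non-monotone rule that rejects everything when the fractional part of $\sum_jp_j$ is at most $\alpha$ has FDR $\pi_0\alpha$, and is not contained in BH. Under the weaker requirement $\mathrm{FDR}\le\alpha$ there is no largest procedure. The $m$ rules that test one hypothesis at level $\alpha$ are each valid, but a rule containing all of them fails under the global null.}
\end{remark}

\subsection{Correlated tests}

In Examples \ref{e2} and \ref{e3} we may use two-sided $p$-values directly. We may also list each hypothesis twice, once for each sign, with weight $a_i$, the corresponding one-sided $p$-value and $u=1/2$. Procedure \ref{p1} for this doubled family, with budget $\alpha_i/2$ for each sign, is called the \emph{signed procedure}.

\begin{corollary}\label{cor2}
In Example \ref{e2} or \ref{e3}, let $\alpha_i\le a_i/A$ for all $i$.
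\begin{itemize}
\item[{\rm(i).}] With two-sided $p$-values, Procedure \ref{p1} with $\beta_i\equiv\alpha_i$ satisfies
\begin{equation}\label{exact}
\wFDR=\sum_{i\in\Hn}\alpha_i\qquad\mbox{at every parameter value.}
\end{equation}
Up to null sets, it is the only monotone procedure with this property.
\item[{\rm(ii).}] The signed procedure also satisfies (\ref{exact}). If wrong signs are counted as errors, its wFDR is at most $\sum_{i\in\Hn}\alpha_i+\frac12\sum_{i\notin\Hn}\alpha_i$.
\item[{\rm(iii).}] In Example \ref{e2} with upper-tailed tests, suppose that all $\Sigma_{ij}\ge0$ and $\alpha_i\le a_i/(2A)$. Then Procedure \ref{p1} with $\beta_i\equiv\alpha_i$ contains weighted BH.
\end{itemize}
\end{corollary}

No condition is placed on the signs or sizes of the correlations in (i) and (ii). When $\Sigma=I$, both procedures reduce to weighted BH.

\subsection{Comparison with earlier optimality results}

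Spj{\o}tvoll (1972), Sun and Cai (2007) and Basu et al.\ (2018) optimize under constraints that are linear in the decisions. The dilution effect does not arise there. For the FDR itself, Guo and Rao (2008) and Finner et al.\ (2009) study optimal critical values for stepwise procedures. Rosset et al.\ (2022) obtain optimal procedures for a chosen power objective from an infinite linear program. Sun and Wang (2026) give complete classes for procedures based on e-values. Corollary \ref{cor1} differs in that one procedure is optimal for all objectives, against competitors of any monotone form.

BH can be uniformly improved under the requirement $\mathrm{FDR}\le\alpha$ (Solari and Goeman, 2017; Goeman, 2026). Corollary \ref{cor1} shows that any monotone improvement must give up the bound $\pi_0\alpha$.

The closest work is Fithian and Lei (2022). The decomposition (\ref{dec}), the conditioning in Examples \ref{e2} and \ref{e3}, and the idea of recalibrating recursively are theirs. They calibrate against an estimate of the number of rejections, and prune at random when the estimate is too large. Data-dependent budgets appear in Luo et al.\ (2022). Passing to a largest fixed point is the standard device of Tarski (1955). To our knowledge, the comparison principle, the converse for BH, and the exactness, uniqueness and maximality of Procedure \ref{p1} are new.

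\section{Power and Asymptotics}

\subsection{Power under correlation}

We next show that exact control need not cost power relative to BH. Consider the signed procedure in Example \ref{e2}, with $a_i=1$ and $\alpha_i=\alpha/m$, where $0<\alpha<1$. Let $\Lambda$ be the largest eigenvalue of $\Sigma$, and let $N_x(z)=\#\{j:|x_j|\ge z\}$.

\begin{theorem}\label{t3}
{\rm(i).} Let $0<\varepsilon<1$ and $\alpha'=(1-\varepsilon)\alpha$, and define $z_B$ by $2m\Pb(z_B)=\alpha'$. Suppose that $y\in\mathbb R^m$ and $z_0\in(0,z_B]$ satisfy
\begin{equation}\label{cert}
N_y(z+\varepsilon)\ge\frac{2m\Pb(z)}{\alpha'}+\frac{\Lambda(z-z_0)^2}{\varepsilon^4}\qquad\mbox{for all }z\in[z_0,z_B).
\end{equation}
Then, at $X=y$, the signed procedure rejects every $H_i$ with $|y_i|\ge z_0$.

{\rm(ii).} Let $m\to\infty$ with $\Lambda$ bounded. Suppose that the empirical distribution of the $\mu_i$ converges weakly to a distribution $G$ that is not the point mass at zero. Put
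\[
T(z)=\int\{\Pb(z-v)+\Pb(z+v)\}\,dG(v),
\]
and let $z^*$ solve $2\Pb(z^*)=\alpha T(z^*)$. For every $z_0>z^*$, with probability tending to one, the signed procedure rejects every $H_i$ with $|X_i|\ge z_0$.
\end{theorem}

The number $z^*$ is the limiting cutoff of BH. Thus the signed procedure asymptotically makes all but a vanishing fraction of the BH discoveries, while its FDR is exactly $\pi_0\alpha$ for every $m$.

\subsection{Procedures that adapt to the null proportion}

Under the weaker requirement $\wFDR\le\alpha$, a procedure may estimate the null proportions. The next theorem bounds what can be gained in this way.

Consider $K$ classes of independent hypotheses. Class $k$ holds a limiting fraction $\gamma_k>0$ of them, with weight $a_k$ and gain $b_k$. Each of its hypotheses is null with probability $\pi_k>0$. Its $p$-values have a continuous concave marginal distribution function $F_k$, with $F_k(0)=0$. Fix $\lambda\in(0,1)$, put $\bar\pi_k=\{1-F_k(\lambda)\}/(1-\lambda)$, and define
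\[
V=\max\Big\{\sum_k\gamma_kb_k\{F_k(t_k)-\pi_kt_k\}:\ t\in[0,\lambda]^K,\ \sum_k\gamma_ka_k\{\bar\pi_kt_k-\alpha F_k(t_k)\}\le0\Big\}.
\]
Call a procedure \emph{$\lambda$-regular} if it has three properties. Lowering any $p$-values never removes a rejection. It treats the hypotheses within a class symmetrically. It never rejects a $p$-value above $\lambda$, and does not use the exact value of such a $p$-value. An example is the procedure of Storey et al.\ (2004).

\begin{theorem}\label{t4}
Suppose that a sequence of $\lambda$-regular procedures has $\wFDR\le\alpha$ whenever the $p$-values are independent and the nulls are uniform, whatever the non-null distributions. Then $\limsup_m\ETP/m\le V$ in the model above.
\end{theorem}

If the non-null $p$-values lie below $\lambda$, then $\bar\pi_k=\pi_k$, and $V$ is the limiting value of the oracle problem of Basu et al.\ (2018). Their oracle therefore bounds the power of regular procedures under the wFDR itself. For unrestricted rules, the analogous bound can fail (Nie and Wu, 2023).

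\section{Practical Issues}

\subsection{Choosing budgets}

Constant budgets $\beta_i=\alpha a_iw_i/A$, with $\sum_ia_iw_i=A$, correspond to procedural weights $w_i$. Making $w_i$ constant within classes allocates the level among the classes.

Budgets can also depend on the data. Let $g_i(X)\ge0$ satisfy $\sum_ig_i\le\alpha$, and put $\beta_i(s)=\int g_i\,dK_i(s,\cdot)$. Then $E_P\beta_i(S_i)=E_Pg_i$ for each true null, so $\beta$ lies in (\ref{feas}). For instance, $g_i=\alpha a_iI(p_i>\lambda)/\sum_ja_jI(p_j>\lambda)$ moves budget towards the hypotheses that look null. This gives an analogue of the procedure of Storey et al.\ (2004) that controls the wFDR in each of Examples \ref{e1}--\ref{e3}.

\subsection{Computation}

By Theorem \ref{t2}(iii), the iteration can be run upwards from $\tau\equiv0$. Each iterate is a valid procedure that contains the previous one, so the iteration may be stopped after any fixed number of steps. For two independent, equally weighted tests, the first iterate is the Bonferroni procedure, the second is Holm's procedure, and the limit is BH. In the examples each step requires one-dimensional integrals. These integrals are nested, so the cost grows quickly with the number of steps.

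\section{Discussion}

A monotone procedure is determined by the way it spends its error rate. BH is the procedure that spends it evenly under independence, and Procedure \ref{p1} does the same under known dependence.

The results have three limitations. First, the kernels $K_i$ must be known, so an unknown correlation matrix is not covered. Second, in the normal models, Procedure \ref{p1} is unique among exact monotone procedures and largest among those that satisfy the bound conditionally. We do not claim that it contains every procedure that satisfies (\ref{add}) unconditionally. This resembles the classical restriction to similar tests. Under two-sided dependence, BH itself need not be monotone in our sense. Third, we have no fast algorithm for the limit. Finding one, and choosing the best adaptive budgets in (\ref{feas}), remain open problems.

\section{Proofs}

We use three facts about (\ref{B}). First, $c_i^\tau(s)=B_i(\tau_i(s);s,\tau)$. Second, $B_i(t;s,\tau)$ is nonincreasing in $\tau$. Third, since $p_i$ is uniform under $K_i(s,\cdot)$,
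\begin{equation}\label{slope}
\frac{a_i}{A}(t'-t)\le B_i(t';s,\tau)-B_i(t;s,\tau)\le t'-t\qquad(t\le t').
\end{equation}
A $P_0$-null set has $K_i(S_i,\cdot)$-measure zero a.s. Hence almost sure relations between thresholds carry over to budgets and to $\Gamma$.

\subsection{Proof of Theorem \ref{t1}}

We prove a slightly stronger statement.

\begin{lemma}\label{l1}
Assume Conditions \ref{c1} and \ref{c2}. Suppose that, for each $i$, $c_i^\tau(S_i)\le c_i^{\tau'}(S_i)$ a.s.\ on the event $\{\tau_i(S_i)>\tau'_i(S_i)\}$. Then $\tau_i(S_i)\le\tau_i'(S_i)$ a.s.\ for each $i$.
\end{lemma}

\noindent\emph{Proof.} Let $\kappa_i=\max(\tau_i,\tau'_i)$, so that $R_\kappa=R_\tau\cup R_{\tau'}$. Where $\kappa_i=\tau'_i$, we have $c_i^\kappa\le c_i^{\tau'}$ because $B_i$ is nonincreasing in its last argument. Elsewhere $\kappa_i=\tau_i$, and $c_i^\kappa\le c_i^\tau\le c_i^{\tau'}$. Define
\[
D_i=\frac{a_iI(i\in R_\kappa)}{a(R_\kappa)}-\frac{a_iI(i\in R_{\tau'})}{a(R_{\tau'})}.
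\]
Then $|D_i|\le1$, and
\[
E_0(D_i\mid S_i)=c_i^\kappa-c_i^{\tau'}\le0,\qquad\sum_iD_i=I(R_\kappa\ne\emptyset)-I(R_{\tau'}\ne\emptyset)\ge0 .
\]
Taking expectations shows that all these inequalities are equalities a.s. By (\ref{pot}),
\begin{equation}\label{zero}
0=E_0\Big(\Psi\sum_iD_i\Big)=\sum_iE_0\{\varphi_i(S_i)D_i\}+\sum_iE_0\{h_i(p_i)D_i\}=\sum_iE_0\{h_i(p_i)D_i\}.
\end{equation}

Now condition on $S_i$. If $\tau'_i=0$, then $c_i^\kappa=c_i^{\tau'}=0$. By (\ref{slope}), $\kappa_i=0$, and so $D_i=0$ a.s. If $\tau'_i>0$, then
\[
E_0\{h_i(p_i)D_i\mid S_i\}=E_0\big[\{h_i(p_i)-h_i(\tau'_i)\}D_i\mid S_i\big].
\]
We examine the integrand on three ranges.
\begin{itemize}
\item For $p_i\le\tau'_i$, both procedures reject $H_i$. So $D_i\le0$, while $h_i(p_i)\ge h_i(\tau_i')$.
\item For $\tau'_i<p_i\le\kappa_i$, we have $D_i>0$ and $h_i(p_i)<h_i(\tau'_i)$.
\item For $p_i>\kappa_i$, we have $D_i=0$.
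\end{itemize}
The conditional expectation is therefore nonpositive, and it is strictly negative if $\kappa_i>\tau'_i$. By (\ref{zero}), $\kappa_i=\tau'_i$ a.s. \qed

\subsection{Proof of Theorem \ref{t2}}

The map $\Gamma$ preserves order, and $\tau$ has budgets at most $\beta$ if and only if $\tau\le\Gamma(\tau)$. Also, by (\ref{slope}), if $B_i(t;s,\tau^n)\to B_i(t;s,\tau)$ for all $t$, then $\Gamma_i(\tau^n)(s)\to\Gamma_i(\tau)(s)$.

\noindent\underline{\emph{Part (i)}}. Since $\tau^1\le\tau^0$, the iterates decrease to a limit $\tau^\beta$. The sets $R_{\tau^n}$ decrease to $R_{\tau^\beta}$ at every sample point, because rejection is defined by a weak inequality. Bounded convergence gives $\tau^\beta=\Gamma(\tau^\beta)$. The claims follow from the continuity of $B_i$ in $t$ and the bound $B_i(u;s,\tau)\ge ua_i/A$.

\noindent\underline{\emph{Part (ii)}}. Suppose that $\tau\le\Gamma(\tau)$. We have $\tau\le\tau^0$, and $\tau\le\tau^n$ implies $\tau\le\Gamma(\tau)\le\tau^{n+1}$. Hence $\tau\le\tau^\beta$. The argument applies both a.s.\ and everywhere.

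\noindent\underline{\emph{Part (iii)}}. If $\tilde\tau^0\le\Gamma(\tilde\tau^0)$, then the iterates satisfy $\tilde\tau^n\le\Gamma(\tilde\tau^n)$ for all $n$. So they have budgets at most $\beta$, and they increase to a limit $\tilde\tau\le\tau^\beta$. The sets $R_{\tilde\tau^n}$ converge to $R_{\tilde\tau}$ outside the null event that $p_j=\tilde\tau_j(S_j)$ for some $j$. Hence $\tilde\tau=\Gamma(\tilde\tau)$ a.s. Where $\tau^\beta_i>\tilde\tau_i$, we have $\tilde\tau_i<u$, and so $c_i^{\tilde\tau}=\beta_i\ge c_i^{\tau^\beta}$. Lemma \ref{l1} gives $\tau^\beta\le\tilde\tau$ a.s. \qed

\subsection{Proofs of the corollaries}

\noindent\underline{\emph{Corollary \ref{cor1}}}. Let $H_i$ be the only true null, and let the other $p$-values be uniform on arbitrary intervals. By (\ref{dec}), the wFDR is the average of $c_i$ over the resulting box. By the Lebesgue differentiation theorem, an inequality or equality between such averages for all boxes holds between the budgets a.e. Part (i) now follows from Theorem \ref{t1}. Likewise, (\ref{add}) implies $c_i\le\alpha_i$ a.e.

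We next recall the standard leave-one-out description of weighted BH. Sets satisfying (\ref{sc}) are closed under unions, so a largest one, $R$, exists. Let $R^{(i)}$ be this set when $p_i$ is replaced by $0$. Then $R\cup\{i\}\subseteq R^{(i)}$. If $i\in R$, it follows that $p_i\le\alpha_ia(R^{(i)})/a_i$. Conversely, if this inequality holds, then $R^{(i)}$ satisfies (\ref{sc}) for the original data, and so $R=R^{(i)}$. Weighted BH is thus monotone, with
\[
\tau'_i=\min\{1,\alpha_ia(R^{(i)})/a_i\},\qquad c_i^{\tau'}=a_i\tau'_i/a(R^{(i)}).
\]
Its budget equals $\alpha_i$ wherever $\tau'_i<1$, so Lemma \ref{l1} gives (ii). If $\alpha_i\le a_i/A$, its budget equals $\alpha_i$ everywhere. Any procedure with equality in (\ref{add}) has the same budgets a.e., and Theorem \ref{t1} gives (iii). \qed

\medskip
\noindent\underline{\emph{Corollary \ref{cor2}}}. (i) The budgets equal $\alpha_i$ by Theorem \ref{t2}(i), and (\ref{dec}) gives (\ref{exact}). Suppose that another monotone procedure satisfies (\ref{exact}). Then $E\,c_i(S_i)=\alpha_i$ whenever $\mu_i=0$ and all the other $\mu_j$ are nonzero. The corresponding laws of $S_i$ form an exponential family whose natural parameter set contains an open set. By completeness (Lehmann and Romano, 2005, Theorem 4.3.1), $c_i=\alpha_i$ a.s. Theorem \ref{t1} gives uniqueness.

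(ii) Since $u=1/2$, a.s.\ at most one sign of each hypothesis has a $p$-value at most $u$. The denominator in (\ref{B}) is therefore at most $A$ on the range of integration, and $B_i(1/2;s,\tau)\ge a_i/(2A)\ge\alpha_i/2$ for almost every $s$. So each sign has budget exactly $\alpha_i/2$, which gives (\ref{exact}).

Now let $\mu_i>0$; the other case is symmetric. Given $S_i=s$, the law of $X$ has density $e^{\eta W}/\int e^{\eta W}dK_i(s,\cdot)$ with respect to $K_i(s,\cdot)$, for some $\eta>0$. Here $W=X_i$ in Example \ref{e2}. In Example \ref{e3}, $W$ is the inner product of $X$ with the residual of the $i$th column of $Z$ on the other columns. In both cases $W$ is symmetric under $K_i(s,\cdot)$, so the normalizing integral is at least one. A negative sign is declared only if $W\le0$, and there the density is at most one. The wrong sign thus contributes at most $\alpha_i/2$.

(iii) With $S_i$ fixed, lowering $p_i$ lowers or preserves all the other $p$-values, and so can only enlarge the weighted BH set. Hence weighted BH is monotone, and its thresholds are at most $\alpha_iA/a_i\le1/2$. Suppose that it rejects $H_i$ at $p_i=t>0$. Then (\ref{sc}) shows that $a_i/a(R)\le\alpha_i/t$ for all $p_i\le t$. Its budget is therefore at most $\alpha_i$, and Theorem \ref{t2}(ii) applies. \qed

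\subsection{Proof of Theorem \ref{t3}}

\noindent\underline{\emph{Part (i)}}. We construct a monotone competitor tailored to $y$. Let $\|w\|^2=w^\top\Sigma^{-1}w$, and define
\[
L(x)=\min\{z_0+\varepsilon\|x-y\|,\ z_B\}.
\]
The competitor rejects $H_i$, with the sign of $x_i$, if $|x_i|\ge L(x)$. We claim that, whenever its rejection set $R$ is nonempty,
\begin{equation}\label{count}
|R|\ge2m\Pb(L(x))/\alpha' .
\end{equation}
This is clear if $L(x)=z_B$. If $L(x)=z<z_B$, then $\sum_j(x_j-y_j)^2\le\Lambda\|x-y\|^2=\Lambda(z-z_0)^2/\varepsilon^2$. So at most $\Lambda(z-z_0)^2/\varepsilon^4$ coordinates of $x$ differ from those of $y$ by more than $\varepsilon$. Hence (\ref{count}) follows from (\ref{cert}).

Fix $S_i=s$, so that $x=s+r\Sigma_{\cdot i}$ with $r=x_i$. Since $\|\Sigma_{\cdot i}\|=1$, the function $L$ is $\varepsilon$-Lipschitz in $r$. A positive sign is therefore declared exactly when $r\ge r_0$, where $r_0>0$ is the unique solution of $r=L$. Thus the competitor is monotone, with threshold $\tau=\Pb(r_0)<1/2$. For $r\ge r_0$ we have $L\le(1-\varepsilon)r_0+\varepsilon r$. By log-concavity of $\Pb$, it follows that $\Pb(L)\ge\tau^{1-\varepsilon}\Pb(r)^\varepsilon$. By (\ref{count}), the budget of the positive sign is at most
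\[
\frac{\alpha'}{2m}\int_0^\tau\frac{dv}{\tau^{1-\varepsilon}v^\varepsilon}=\frac{\alpha'}{2m(1-\varepsilon)}=\frac{\alpha}{2m}.
\]
The negative sign is treated in the same way. These bounds hold for every $s$, so by Theorem \ref{t2}(ii) the signed procedure contains the competitor everywhere. Since $L(y)=z_0$, the result follows.

\noindent\underline{\emph{Part (ii)}}. The ratio $T(z)/\{2\Pb(z)\}$ increases strictly from $1$ to $\infty$ on $[0,\infty)$, because the folded normal family has monotone likelihood ratio. Hence $z^*$ is unique, and $\alpha T(z)>2\Pb(z)$ for $z\ge z_0$.

The Hadamard powers of $\Sigma$ have largest eigenvalue at most $\Lambda$, by the Schur product theorem. Expanding the indicators in Hermite polynomials therefore gives
\begin{equation}\label{var}
\mathrm{Var}\,N_X(w)\le\Lambda\sum_j\mathrm{Var}\,I(|X_j|\ge w)\le\Lambda\,EN_X(w).
\end{equation}
In particular, $N_X(w)/m\to T(w)$ in probability for each fixed $w$.

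Choose $\gamma,d>0$ such that at least $\gamma m$ of the $|\mu_i|$ exceed $d$ for all large $m$. Choose $z_1>z_0$ such that $\gamma\Pb(z-d/2)\ge16\Pb(z)/\alpha$ for $z\ge z_1$. Then choose $\varepsilon<\min(1/2,d/4)$ so small that $T(z+2\varepsilon)>2\Pb(z)/\alpha'$ on $[z_0,z_1]$. For each $z$, let $w(z)$ be the smallest multiple of $\varepsilon$ that is at least $z+\varepsilon$. We verify (\ref{cert}) for $y=X$, using $N_X(z+\varepsilon)\ge N_X(w(z))$.

On $[z_0,z_1]$, $w(z)$ takes finitely many values and the last term of (\ref{cert}) is bounded. So (\ref{cert}) holds on this range with probability tending to one.

For $z\in[z_1,z_B]$, we have
\[
EN_X(w(z))\ge\gamma m\Pb(z-d/2)\ge M_m:=\gamma m\Pb(z_B-d/2).
\]
Since $m\Pb(z_B)$ is constant, $M_m$ grows faster than any power of $z_B$. On this range $w(z)$ takes $O(z_B)$ values. By (\ref{var}) and Chebyshev's inequality, with probability $1-O(z_B/M_m)$ all the corresponding counts are at least half their means. On this event,
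\[
N_X(z+\varepsilon)\ge\frac{\gamma m}{2}\Pb(z-d/2)\ge\frac{4m\Pb(z)}{\alpha}+\frac{M_m}{4}.
\]
As $\alpha'\ge\alpha/2$, this implies (\ref{cert}) for large $m$. Part (i) completes the proof. \qed

\subsection{Proof of Theorem \ref{t4}}

Let $f_k$ be the right derivative of $F_k$. It is nonincreasing, and $f_k\ge\bar\pi_k\ge\pi_k$ on $[0,\lambda]$. Put $\psi_k=1-\pi_k/f_k$. With $k(i)$ the class of $H_i$, define
\[
U(p)=\frac1m\sum_{i\in R(p)}b_{k(i)}\psi_{k(i)}(p_i).
\]
Then $\ETP/m=EU$. By regularity, $U$ is bounded, symmetric within classes and nonincreasing in each $p_i$. It is unchanged when the $p$-values above $\lambda$ are replaced by $1$.

Suppose that the conclusion fails. Then for some $\varepsilon>0$, along a subsequence, $P(U>V+\varepsilon)$ is bounded away from zero. By the Glivenko--Cantelli theorem, there are points $p^{(m)}$ with $U(p^{(m)})>V+\varepsilon$ whose class-wise empirical distribution functions converge uniformly to the $F_k$.

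Fix $\eta\in(0,1)$ and consider a second model $Q$, again with independent hypotheses. A hypothesis in class $k$ is null with probability $(1-\eta)\bar\pi_k$. With probability $\eta$ it is non-null and its $p$-value is $0$. Otherwise it is non-null, and its $p$-value has density proportional to $f_k-\bar\pi_k$ on $[0,\lambda]$. This last function has integral $1-\bar\pi_k$. So on $[0,\lambda]$ the marginal distribution function under $Q$ is
\[
\eta+(1-\eta)F_k\ \ge\ F_k+\eta\{1-F_k(\lambda)\},
\]
and $F_k(\lambda)<1$. With $Q$-probability tending to one, the empirical distribution functions therefore dominate those of $p^{(m)}$ on $[0,\lambda]$. By symmetry and monotonicity of $U$, we get $Q(U>V+\varepsilon)\to1$.

Under $Q$, the posterior null probability $\ell_i$ is $0$ if $p_i=0$, and is $\bar\pi_{k(i)}/f_{k(i)}(p_i)$ if $0<p_i\le\lambda$. It is nondecreasing in $p_i$. Let $\rho=\sum_{i\in R}a_{k(i)}\ell_i/a(R)$. The procedure controls the wFDR given the set of true nulls, so $E_Q\rho\le\alpha$. By Markov's inequality, $Q(\rho\le\alpha+\eta)\ge\eta/(\alpha+\eta)$.

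For large $m$ we can therefore choose a sample point with the following properties: $U>V+\varepsilon$; $\rho\le\alpha+\eta$; there are no ties among the positive $p$-values; and the class-wise averages of $1$, $\ell_i$ and $\psi_k(p_i)$, each multiplied by $I(p_i\le t)$, are within $o(1)$ of their expectations, uniformly in $t\le\lambda$.

Within each class, replace the rejected $p$-values by the same number of smallest ones, and add all the zeros. This neither decreases the sum defining $U$ nor increases $\rho$. The new set has the form $\{i:p_i\le t_{k(i)}\}$ with $t\in[0,\lambda]^K$. Consequently,
\begin{align*}
\sum_k\gamma_kb_k\big[\eta+(1-\eta)\{F_k(t_k)-\pi_kt_k\}\big]&\ge V+\varepsilon-o(1),\\
\sum_k\gamma_ka_k\big[(1-\eta)\bar\pi_kt_k-(\alpha+\eta)\{\eta+(1-\eta)F_k(t_k)\}\big]&\le o(1).
\end{align*}
Let $m\to\infty$ and then $\eta\to0$, along subsequences on which $t$ converges. The limit is feasible in the definition of $V$ and has value at least $V+\varepsilon$. This is a contradiction. \qed

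\section*{References}
\begingroup\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Basu, P., Cai, T. T., Das, K. and Sun, W. (2018). Weighted false discovery rate control in large-scale multiple testing. \emph{J. Amer. Statist. Assoc.} 113, 1172--1183. arXiv:1508.01605.

Benjamini, Y. and Hochberg, Y. (1995). Controlling the false discovery rate: a practical and powerful approach to multiple testing. \emph{J. R. Stat. Soc. B} 57, 289--300.

Benjamini, Y. and Hochberg, Y. (1997). Multiple hypotheses testing with weights. \emph{Scand. J. Statist.} 24, 407--418.

Benjamini, Y. and Yekutieli, D. (2001). The control of the false discovery rate in multiple testing under dependency. \emph{Ann. Statist.} 29, 1165--1188.

Blanchard, G. and Roquain, E. (2008). Two simple sufficient conditions for FDR control. \emph{Electron. J. Stat.} 2, 963--992.

Dobriban, E. (2026). The Benjamini--Hochberg procedure can fail to control the FDR for correlated two-sided Gaussian tests. arXiv:2607.12208.

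Finner, H., Dickhaus, T. and Roters, M. (2009). On the false discovery rate and an asymptotically optimal rejection curve. \emph{Ann. Statist.} 37, 596--618.

Fithian, W. and Lei, L. (2022). Conditional calibration for false discovery rate control under dependence. \emph{Ann. Statist.} 50, 3091--3118.

Genovese, C. R., Roeder, K. and Wasserman, L. (2006). False discovery control with $p$-value weighting. \emph{Biometrika} 93, 509--524.

Goeman, J. (2026). A uniform improvement of the Benjamini--Hochberg procedure via e-closure. arXiv:2606.01854.

Guo, W. and Rao, M. B. (2008). On optimality of the Benjamini--Hochberg procedure for the false discovery rate. \emph{Statist. Probab. Lett.} 78, 2024--2030.

Heller, R. and Rosset, S. (2021). Optimal control of false discovery criteria in the two-group model. \emph{J. R. Stat. Soc. B} 83, 133--155.

Lehmann, E. L. and Romano, J. P. (2005). \emph{Testing Statistical Hypotheses}, 3rd ed. Springer.

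Lei, L. (2026). How much can Gaussian dependence inflate the Benjamini--Hochberg procedure's FDR? arXiv:2607.14812.

Luo, Y., Fithian, W. and Lei, L. (2022). Improving knockoffs with conditional calibration. arXiv:2208.09542.

Nie, Y. and Wu, Y. (2023). Large-scale multiple testing: fundamental limits of false discovery rate control and compound oracle. arXiv:2302.06809.

Ramdas, A., Barber, R. F., Wainwright, M. J. and Jordan, M. I. (2019). A unified treatment of multiple testing with prior knowledge using the p-filter. \emph{Ann. Statist.} 47, 2790--2821.

Rosset, S., Heller, R., Painsky, A. and Aharoni, E. (2022). Optimal and maximin procedures for multiple testing problems. \emph{J. R. Stat. Soc. B} 84, 1105--1128.

Solari, A. and Goeman, J. J. (2017). Minimally adaptive BH: a tiny but uniform improvement of the procedure of Benjamini and Hochberg. \emph{Biom. J.} 59, 776--780.

Spj{\o}tvoll, E. (1972). On the optimality of some multiple comparison procedures. \emph{Ann. Math. Statist.} 43, 398--411.

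Storey, J. D., Taylor, J. E. and Siegmund, D. (2004). Strong control, conservative point estimation and simultaneous conservative consistency of false discovery rates: a unified approach. \emph{J. R. Stat. Soc. B} 66, 187--205.

Sun, L. and Wang, R. (2026). Admissibility and complete classes for false discovery rate control with e-values. arXiv:2607.14380.

Sun, W. and Cai, T. T. (2007). Oracle and adaptive compound decision rules for false discovery rate control. \emph{J. Amer. Statist. Assoc.} 102, 901--912.

Tarski, A. (1955). A lattice-theoretical fixpoint theorem and its applications. \emph{Pacific J. Math.} 5, 285--309.

Wei, Z. (2026). Uniform FDR consistency of the Benjamini--Hochberg procedure under Gaussian dependence. arXiv:2611.40273.

\endgroup
\end{document}
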